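\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{cite,enumerate,hyperref}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\LOCAL}{$\mathcal{LOCAL}$}
\newcommand{\rt}{\mathsf{root}}
\newcommand{\acc}{\mathsf{acc}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\hash}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\dfc}{def}

\title{Distance-Bounded Network Design and Multicommodity Flow LPs\\ Are Inherently Sequential to Approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Explicit packing and covering linear programs can be approximated in polylogarithmic parallel time. The LPs used in network design and routing have a variable for every path, and the known parallel and distributed solvers for them pay for the length $D$ of the paths. We show that this cost is inherent. Unless $\mathrm{EXP}=\mathrm{PSPACE}$, no deterministic algorithm of polylogarithmic depth approximates the value of \emph{directed multicommodity flow} within a factor of $2^{\log^{1-\epsilon}n}$, for any fixed $\epsilon>0$, even in acyclic graphs with unit capacities. The same holds for the LP relaxations of Directed $k$-Spanner, Directed Steiner Network and Shallow-Light Steiner Network. In fact, such an algorithm exists if and only if every problem in $\mathrm P$ can be solved in polylogarithmic depth. To our knowledge, even a parallel approximation scheme had not been ruled out for any of these LPs.

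We also prove an unconditional distributed lower bound. Dinitz and Nazari solve distance-bounded network design LPs in $O(D\log n)$ rounds of the \LOCAL{} model. We show that if each demand knows only its own allowed paths and messages have polynomial size, then $\Omega(D)$ rounds are necessary even on a complete network, with unlimited local computation and a polynomial approximation ratio.
\end{abstract}

\section{Introduction}

Many algorithms for network design and routing begin by solving a linear program over paths. We are given a graph and a set of demand pairs, and each pair sends flow along its allowed paths. In \emph{network design} we buy capacity $x_e$ on each edge $e$, and every demand may use all of it. In \emph{multicommodity flow} the capacities are given and the demands compete for them. LPs of the first kind underlie the approximation algorithms for directed spanners and Steiner forests~\cite{DK11,BBMRY13}. LPs of the second kind are the classical application of multiplicative weights methods~\cite{PST95,GK07}.

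Dinitz and Nazari~\cite{DN17} observed that for spanner problems the rounding step is easy to distribute, which leaves the LP as the obstacle. They gave a $(1+\epsilon)$-approximation for these LPs in $O((D/\epsilon)\log n)$ rounds of the \LOCAL{} model, where $D$ is the length of the longest allowed path. Their algorithm gathers each cluster of a network decomposition at one node, which then runs a sequential LP solver. Explicit packing and covering LPs need nothing of this kind. They are solved by a polylogarithmic number of simple parallel updates~\cite{LN93,You01,KMW06}.

Is there a solver of the second type for LPs over paths? Young~\cite{You01} asked a general form of this question: can the number of parallel iterations be polylogarithmic in the number of constraints when there are exponentially many variables? There are reasons to expect a positive answer. Shortest paths can be computed in polylogarithmic depth. So can approximate single-commodity flows, using randomness~\cite{KUW86,SS91}. In undirected graphs without length bounds, approximate multicommodity flows can be computed in depth $n^{o(1)}$~\cite{HJLSW25}.

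We show that the answer is negative, and remains so for very large approximation ratios. A crude estimate of the optimum of one of these LPs suffices to evaluate an arbitrary Boolean circuit.

\subsection{Our Results}

We prove a conditional lower bound for explicitly given graphs and an unconditional lower bound for distributed algorithms.

\subsubsection{Hardness of parallel approximation}

We consider the following LPs, which are defined in Section~\ref{sec:prelim}.
\begin{enumerate}[(a)]
\item The LP relaxation of \textsc{Directed $k$-Spanner}.
\item The LP relaxation of \textsc{Directed Steiner Network}, with or without distance constraints.
\item The LP relaxation of \textsc{Shallow-Light Steiner Network} in undirected graphs.
\item Maximum multicommodity flow and maximum concurrent flow in directed acyclic graphs.
\item The same two flow problems in undirected graphs, with a bound on the length of the paths.
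\end{enumerate}
All costs, lengths and capacities are $1$, and $n$ is the number of vertices.

\begin{theorem}\label{thm:main}
Fix $0<\epsilon<1$ and any of the LPs (a)--(e). Its optimal value can be approximated within a factor of $2^{\log^{1-\epsilon}n}$ in polylogarithmic depth if and only if every problem in $\mathrm P$ can be solved in polylogarithmic depth. In particular, there is no such deterministic algorithm unless $\mathrm{EXP}=\mathrm{PSPACE}$.
\end{theorem}

The equivalence also holds if both sides allow randomization. The theorem covers any distributed algorithm with polylogarithmically many rounds whose computation in each round has polylogarithmic depth, on any communication network. This includes multiplicative weights and gradient methods built on shortest-path computations.

The same reduction gives evidence for much larger depth.

\begin{theorem}\label{thm:fine}
\begin{enumerate}[(i)]
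\item Fix $\gamma,\epsilon\in(0,1)$. Suppose one of (a)--(c) has a $2^{\log^{1-\epsilon}n}$-approximation with depth $D^{\gamma}\polylog n$ and quasi-polynomial work. Then circuits with $N$ gates can be evaluated with depth $N^{\gamma}\polylog N$ and quasi-polynomial work.
\item Suppose one of (a)--(e) has an $n^{o(1)}$-approximation with depth $n^{o(1)}$ and work $n^a$, where $a\ge1$. Then for every constant $S\ge2$, straight-line programs with $S$ registers over a prime field $\F_q$ and at most $\sqrt q$ arbitrary two-register instructions can be evaluated with depth $q^{o(1)}$ and work $q^{O(a\log S)}$.
\end{enumerate}
\end{theorem}

By part (i), a polynomial improvement over a linear dependence on $D$ would give a polynomial parallel speedup for all circuits. In part (ii), the standard way to reach small depth is to tabulate the program on all $q^S$ states. The theorem would replace $S$ by $O(\log S)$ in the exponent.

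The idea of the reduction is as follows. A path in a small graph can remember very little, so it cannot evaluate a circuit directly. It can, however, carry the root of a hash tree over the gate values, and guess the children of a tree node whenever it needs them. Each possible guess is an edge. The hash is short, so many wrong guesses are consistent with it. We let different demands use different hash functions. They all share the correct guess, while a fixed wrong guess is consistent for very few of them. Supporting the true computation is therefore cheap, and supporting false computations is expensive even fractionally.

\subsubsection{An unconditional distributed lower bound}

In the framework of~\cite{DN17}, every demand has an arbitrary set of allowed paths. Consider the \emph{agent model}, in which each demand has an agent that knows the graph and its own set of paths. In each round, all agents simultaneously broadcast a message to all others. Local computation is unlimited, randomness is shared, and the estimate of the optimum must appear in the messages.

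\begin{theorem}\label{thm:agents}
Fix $c\ge1$. For every prime $q$ and every $3\le T<q$ there is a graph with $n=\Theta(Tq^2)$ vertices, $q-1$ demands, costs in $\{0,1\}$ and $D=2T+1$ with the following property. Any algorithm in the agent model that uses $n^c$-bit messages and, with probability at least $2/3$, approximates the network design LP within a factor smaller than $(q-1)/T$, needs $\Omega(T)$ rounds. The same holds for maximum multicommodity flow with unit capacities and $D=O(Tq)$.
\end{theorem}

Thus a constant ratio requires $\Omega(n^{1/3})$ rounds. For $0<\delta<1/3$, a ratio of $o(n^{(1-3\delta)/2})$ requires $\Omega(n^\delta)$ rounds. The path sets in this theorem have exponentially long descriptions, whereas the instances in Theorems~\ref{thm:main} and~\ref{thm:fine} are ordinary graphs.

\subsection{Related Work}

Parallel solvers for positive LPs go back to Luby and Nisan~\cite{LN93}. They were extended to mixed packing and covering and to facility location by Young~\cite{You01,You14}, and distributed versions appear in~\cite{KMW06}. For pure packing and covering, the dependence on the accuracy has recently been reduced to $1/\epsilon$~\cite{DK26}. The iteration bounds of these parallel solvers involve the logarithm of the number of variables, which is about $D\log n$ for an LP over paths. Correspondingly, the distributed flow algorithms of~\cite{AL94,AKR12,HHS23} have polynomial dependence on the path length. Censor-Hillel and Dory~\cite{CD18} proved lower bounds for approximating directed spanners with short messages. Those bounds come from small cuts in the network and do not apply to complete networks or to parallel algorithms.

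General linear programming is $\mathrm P$-complete, even to approximate~\cite{DLR79,Ser91}, and positive LPs are $\mathrm P$-complete to solve exactly~\cite{TX98}. Two-commodity flow is as hard as general linear programming when solved exactly or to inverse polynomial accuracy~\cite{Ita78,DKZ22}. None of this implies a constant gap for the LPs studied here.

Two results are closest to ours. Feige and Kilian~\cite{FK97} showed that refereed games with private messages capture $\mathrm{EXP}$. Kalai, Raz and Regev~\cite{KRR16}, building on no-signaling proofs~\cite{KRR14}, showed that approximately optimizing over a certain fixed polytope is $\mathrm P$-hard under quasi-polynomial reductions. Both use probabilistic checking to obtain LPs with a gap. Our contribution is to obtain such a gap for flow and network design LPs.

Several of our tools are known. Hash trees are due to Merkle~\cite{Mer87}, and were used for memory checking by Blum et al.~\cite{BEGKN94}. Using a fresh field element at each level comes from the sum-check protocol~\cite{LFKN92}. The convexity argument that keeps demands apart goes back to Behrend~\cite{Beh46}, and related devices appear in the directed graph constructions of Hesse~\cite{Hes03} and of Chuzhoy and Khanna~\cite{CK09}. Auxiliary paths that span unwanted edges are standard in spanner reductions~\cite{EP07,DK11}. The proof of Theorem~\ref{thm:agents} is a round elimination argument in the tradition of~\cite{NW93,ANRW15}.

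\section{Preliminaries and Notation}\label{sec:prelim}

An instance consists of a graph $G=(V,E)$, a set $\mathcal S$ of demand pairs, and a set $\mathcal P_d$ of allowed paths for each $d\in\mathcal S$. The largest number of edges on an allowed path is $D$. Given costs $c_e\ge0$, the \emph{network design LP} is
\[
\min \sum_{e}c_ex_e\quad\text{s.t.}\quad
\sum_{P\in\mathcal P_d:\,e\in P}f_P\le x_e\ \ \forall d,e,\qquad
\sum_{P\in\mathcal P_d}f_P\ge1\ \ \forall d,\qquad x,f\ge0 .
\]
For \textsc{Directed $k$-Spanner}, $\mathcal S=E$ and the allowed paths are the directed paths with at most $k$ edges. For \textsc{Directed Steiner Network}, $\mathcal S$ is arbitrary and we allow all directed paths, or all those within a given length bound. For \textsc{Shallow-Light Steiner Network}, the graph is undirected and we allow all paths within a common length bound.

A \emph{multicommodity flow} is a vector $f\ge0$ with $\sum_d\sum_{P\in\mathcal P_d:\,e\in P}f_P\le1$ for every edge $e$. The maximum flow problem maximizes $\sum_P f_P$, and the concurrent flow problem maximizes $\min_d\sum_{P\in\mathcal P_d}f_P$.

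We will bound network design LPs from below in one way only.

\begin{lemma}\label{lem:cuts}
Let $\mathcal S'\subseteq\mathcal S$. For each $d\in\mathcal S'$, let $C_d$ be a set of edges of cost $1$ that meets every path in $\mathcal P_d$. If every edge lies in at most $\kappa$ of these sets, then the network design LP has value at least $|\mathcal S'|/\kappa$.
\end{lemma}
\begin{proof}
A feasible solution has $\sum_{e\in C_d}x_e\ge\sum_{P\in\mathcal P_d}f_P\ge1$. Sum over $d\in\mathcal S'$.
\end{proof}

A \emph{$\rho$-approximation} outputs a number between the optimum and $\rho$ times the optimum. A parallel algorithm is a family of Boolean circuits of bounded fan-in that can be generated in polylogarithmic space. Its \emph{work} is the circuit size. Deterministic polylogarithmic depth coincides with polylogarithmic space~\cite{Bor77}. We also use the fact that evaluating a circuit of NAND gates on a given input is $\mathrm P$-complete under logarithmic-space reductions~\cite{Lad75}.

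Throughout, $q$ is a prime, $\F=\F_q$, $\F^*=\F\setminus\{0\}$ and $[k]=\{1,\dots,k\}$.

\begin{definition}
A \emph{program} has $2^m$ registers $z_0,\dots,z_{2^m-1}$ over $\F$, where $m\ge1$, and $L$ instructions. All registers start at $0$. Instruction $t$ is $z_{b_t}\leftarrow\varphi_t(z_{a_t},z_{b_t})$, where $\varphi_t:\F^2\to\F$ is given by a table. The program \emph{accepts} if the last instruction writes $1$, and \emph{rejects} otherwise. We assume that $\varphi_L$ takes the value $1$ and also some other value, since otherwise the outcome is immediate.
\end{definition}

A \emph{label} is a pair $\sigma=(\sigma(0),\sigma(1))\in\F^2$. Its hash under $\lambda\in\F$ is $\hash{\sigma}{\lambda}=\sigma(0)+\lambda\sigma(1)$. Two distinct labels have the same hash for at most one $\lambda$.

\section{Checking a program with three registers}\label{sec:checker}

Fix a program and a \emph{seed} $r=(r_1,\dots,r_m)\in(\F^*)^m$. Let $z^t$ be the vector of register contents just before instruction $t$. The hash tree of $z^t$ is given by
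\[
H^t_{0,c}=z^t_c,\qquad H^t_{j,c}=H^t_{j-1,2c}+r_jH^t_{j-1,2c+1}\qquad(1\le j\le m,\ 0\le c<2^{m-j}).
\]
The value $H^t_{j,c}$ depends on the seed only through $r_1,\dots,r_j$. Write a register index as $c=\sum_{j=1}^m c_j2^{j-1}$ with $c_j\in\{0,1\}$, and let $\chi_c(r)=\prod_jr_j^{c_j}$. The root is then
\begin{equation}\label{eq:root}
H^t_{m,0}=\sum_c\chi_c(r)z^t_c .
\end{equation}

Algorithm~\ref{alg:check} is a nondeterministic procedure that tries to simulate the program while storing only three field elements.

\begin{algorithm}[h]
\DontPrintSemicolon
\caption{The checker with seed $r$.}\label{alg:check}
\SetKwProg{Proc}{Procedure}{}{}
$(\rt,\acc,\val)\leftarrow(0,0,0)$\;
\For{$t=1,\dots,L$}{
  \textsc{Read}$(a_t)$;\quad $\acc\leftarrow\val$;\quad $\val\leftarrow\rt$\;
  \textsc{Read}$(b_t)$;\quad $\acc\leftarrow\varphi_t(\acc,\val)$\;
  $\rt\leftarrow\rt+(\acc-\val)\chi_{b_t}(r)$;\quad $\val\leftarrow\rt$\;
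}
Accept if $\acc=1$, and reject otherwise\;
\Proc{\textsc{Read}$(c)$}{
  \For{$j=m,\dots,1$}{
    Guess a label $\sigma$ with $\hash{\sigma}{r_j}=\val$, and set $\val\leftarrow\sigma(c_j)$\;
  }
}
\end{algorithm}

The checker makes $T=2mL$ guesses. \emph{Step} $i$ consists of the $i$th guess and the assignments that follow it before the next guess. We write $j(i)$ for the level $j$ of this guess. A \emph{move} is a pair $\xi=(s,\sigma)\in\F^3\times\F^2$, consisting of the state $s=(\rt,\acc,\val)$ before the guess and the label guessed. It is \emph{legal} at step $i$ if $\hash{\sigma}{r_{j(i)}}=\val$, and it then determines the next state. A \emph{run} is a sequence of $T$ legal moves that starts from state $(0,0,0)$ and in which each move leads to the state of the next.

\begin{lemma}\label{lem:checker}
For every seed $r$ there is a run $\xi_i^*(r)=(s_i^*(r),\sigma_i^*(r))$, $i\in[T]$, called the \emph{true run}, such that the following hold.
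\begin{enumerate}[(i)]
\item The true run accepts if and only if the program accepts.
\item The label $\sigma_i^*(r)$ depends on $r$ only through $r_1,\dots,r_{j(i)-1}$.
\item Every other run makes, at some step $i$, a move $(s_i^*(r),\sigma)$ with $\sigma\ne\sigma_i^*(r)$ and $\hash{\sigma}{r_{j(i)}}=\hash{\sigma_i^*(r)}{r_{j(i)}}$.
\end{enumerate}
Moreover, every seed has both an accepting run and a rejecting run.
\end{lemma}
\begin{proof}
At level $j$ of a call \textsc{Read}$(c)$ during instruction $t$, the true run guesses $(H^t_{j-1,2c'},H^t_{j-1,2c'+1})$, where $c'=\lfloor c/2^j\rfloor$. This gives (ii). If the call starts with $\val=H^t_{m,0}$, then all these guesses are legal and the call ends with $\val=z^t_c$. Hence, if iteration $t$ starts with $\rt=\val=H^t_{m,0}$, then $\acc$ receives the value written by instruction $t$. By~\eqref{eq:root}, the iteration ends with $\rt$ and $\val$ equal to the root for the updated registers. Initially the root is $0$, so (i) follows by induction.

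For (iii), take the first step at which the run guesses a different label from the true run. The states before this guess agree, and both moves are legal.

Finally, since $r_1\ne0$, the last guess of a call to \textsc{Read} can set $\val$ to any element of $\F$. A run can therefore give $\varphi_L$ any pair of arguments.
\end{proof}

The last assertion shows that a single seed is useless for deciding the program. The gap will come from part (ii): the correct label at step $i$ does not depend on the field element that is used to test it.

\section{From programs to graphs}\label{sec:graphs}

This section and the next prove the following theorem, from which Theorems~\ref{thm:main} and~\ref{thm:fine} follow.

\begin{theorem}\label{thm:reduction}
For each of the LPs (a)--(e), a program with $L$ instructions and $2^m$ registers over $\F_q$ can be transformed into a feasible instance on $n\le(Lq^m)^{O(1)}$ vertices and a number $\theta>0$ such that:
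\begin{itemize}
\item if the program accepts, then the optimum is at most $\theta$;
\item if the program rejects, then the optimum is at least $\frac{q-1}{4mL}\,\theta$.
\end{itemize}
For (a)--(c) we have $D=4mL+1$. The transformation is deterministic and has depth $\polylog n$ and work $n^{O(1)}$.
\end{theorem}

We first give each demand its own arcs on a common set of vertices. We then turn this structure into an ordinary graph.

\subsection{Templates}

\begin{definition}
A \emph{template} has a vertex set $W$, partitioned into layers $W_1,\dots,W_J$, and a set of \emph{colors}. Each color $\omega$ has a set of start vertices in $W_1$, a set of end vertices in $W_J$, and a set of $\omega$-arcs, each going from one layer to the next. An \emph{$\omega$-path} leads from a start vertex of $\omega$ to an end vertex of $\omega$ along $\omega$-arcs.
\end{definition}

We build two templates with the same colors. A color is a triple
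\[
\omega=(r,\nu,\mu)\in(\F^*)^m\times(\F^*)^m\times\F^5 .
\]
Its \emph{address} at step $i$ is
\[
\alpha_i(\omega)=(r_1,\dots,r_{j(i)-1},\nu_{j(i)},\dots,\nu_m).
\]
The address contains the part of the seed on which the true label depends, and $\nu$ only pads it to length $m$. By Lemma~\ref{lem:checker}(ii), $\sigma_i^*(r)=\sigma_i^*(\alpha_i(\omega))$.

A \emph{shared vertex} is a tuple $(i,\alpha,y,\tau)\in[T]\times(\F^*)^m\times\F^5\times\F^2$. For a move $\xi\in\F^5$ and a label $\tau$, write
\[
w_i(\omega,\xi,\tau)=(i,\ \alpha_i(\omega),\ \xi+\mu,\ \tau).
\]
Given $\omega$, this vertex determines the move $\xi$. The mask $\mu$ makes every value of the third coordinate equally common among the colors. Set
\[
K=(q-1)^mq^5,\qquad M=(q-1)^mK,\qquad \kappa=(q-1)^{m-1}.
\]
There are $M$ colors, and $M/\kappa=(q-1)K$. The set of \emph{true vertices} is
\[
X=\{(i,\alpha,y,\sigma_i^*(\alpha)) : i\in[T],\ \alpha\in(\F^*)^m,\ y\in\F^5\},\qquad |X|=TK .
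\]
The true runs and the set $X$ are used only in the analysis. The reduction does not compute them.

\begin{lemma}\label{lem:count}
Fix a shared vertex $w=(i,\alpha,y,\tau)$ and any function $\xi(r)$ from seeds to moves. At most $\kappa$ colors $\omega=(r,\nu,\mu)$ satisfy
\[
w=w_i(\omega,\xi(r),\tau),\qquad \tau\ne\sigma_i^*(r),\qquad \hash{\tau}{r_{j(i)}}=\hash{\sigma_i^*(r)}{r_{j(i)}} .
\]
\end{lemma}
\begin{proof}
The equation $\alpha_i(\omega)=\alpha$ fixes $m$ of the $2m$ coordinates of $(r,\nu)$, and $r_{j(i)}$ is not among them. It also fixes $\sigma_i^*(r)=\sigma_i^*(\alpha)$. The last two conditions then leave at most one value for $r_{j(i)}$. There are $\kappa$ choices for the other $m-1$ coordinates, and each determines $\mu=y-\xi(r)$.
\end{proof}

\begin{lemma}[Design template]\label{lem:design}
There is a template with $T$ layers in which every color $\omega$ has an $\omega$-path, and:
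\begin{enumerate}[(i)]
\item if the program accepts, then every color $\omega$ has an $\omega$-path inside $X$;
\item if the program rejects, then every color $\omega$ has a vertex set $C_\omega$ that meets all $\omega$-paths, and each vertex lies in at most $\kappa$ of these sets.
\end{enumerate}
\end{lemma}
\begin{proof}
Layer $i$ consists of the shared vertices with first coordinate $i$. Fix $\omega=(r,\nu,\mu)$. Represent a move $\xi=(s,\sigma)$ that is legal at step $i$ for seed $r$ by the vertex $w_i(\omega,\xi,\sigma)$. Add an $\omega$-arc from it to the vertex of every legal move at step $i+1$ that starts in the state to which $\xi$ leads. The start vertices represent the legal first moves from $(0,0,0)$, and the end vertices represent the legal last moves that lead to acceptance. Distinct moves have distinct vertices, so the $\omega$-paths correspond exactly to the accepting runs with seed $r$. Such a run exists by Lemma~\ref{lem:checker}.

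If the program accepts, then the true run gives an $\omega$-path inside $X$. If the program rejects, let
\[
C_\omega=\Bigl\{w_i\bigl(\omega,(s_i^*(r),\tau),\tau\bigr) : i\in[T],\ \tau\ne\sigma_i^*(r),\ \hash{\tau}{r_{j(i)}}=\hash{\sigma_i^*(r)}{r_{j(i)}}\Bigr\}.
\]
Every accepting run differs from the true run, so its path meets $C_\omega$ by Lemma~\ref{lem:checker}(iii). For a fixed vertex $(i,\alpha,y,\tau)$, Lemma~\ref{lem:count} with $\xi(r)=(s_i^*(r),\tau)$ bounds the number of sets that contain it.
\end{proof}

For flows we exchange the roles of paths and cuts. A path that guesses a label now has to visit all the \emph{other} labels with the same hash.

\begin{lemma}[Flow template]\label{lem:flow}
There is a template with $Tq$ layers in which every color $\omega$ has an $\omega$-path, and:
\begin{enumerate}[(i)]
\item if the program accepts, then $X$ meets every $\omega$-path of every color $\omega$;
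\item if the program rejects, then every color $\omega$ has an $\omega$-path $P_\omega$, and each vertex lies on at most $\kappa$ of these paths.
\end{enumerate}
\end{lemma}
\begin{proof}
Layers are indexed by $(i,c)\in[T]\times\{0,\dots,q-1\}$ in lexicographic order. Layer $(i,c)$ contains the shared vertices $(i,\alpha,y,\tau)$ with $\tau(1)=c$. It also contains a \emph{private} vertex $(i,c,\omega,\xi)$ for each color $\omega$ and move $\xi$.

Fix $\omega=(r,\nu,\mu)$. Represent a legal move $\xi=(s,\sigma)$ at step $i$ by a chain of $q$ vertices joined by $\omega$-arcs, one in each layer $(i,c)$. Let $\tau$ be the unique label with $\tau(1)=c$ and $\hash{\tau}{r_{j(i)}}=\hash{\sigma}{r_{j(i)}}$. In layer $(i,c)$ the chain uses $w_i(\omega,\xi,\tau)$ if $\tau\ne\sigma$, and the private vertex $(i,c,\omega,\xi)$ if $\tau=\sigma$.

Join the end of each chain to the beginning of the chain of every legal move that can follow it. The start vertices begin the chains of legal first moves from $(0,0,0)$. The end vertices finish the chains of legal last moves that lead to \emph{rejection}. For a fixed color, the chains of distinct moves are disjoint. The $\omega$-paths therefore correspond exactly to the rejecting runs with seed $r$, and such a run exists.

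Suppose the program accepts. By Lemma~\ref{lem:checker}(iii), a rejecting run makes a move $\xi=(s_i^*(r),\sigma)$ in which $\sigma$ differs from $\sigma_i^*(r)$ but has the same hash. The chain of this move contains $w_i(\omega,\xi,\sigma_i^*(r))\in X$.

Suppose the program rejects, and let $P_\omega$ be the path of the true run. A shared vertex with first coordinate $i$ lies on at most $\kappa$ of these paths, by Lemma~\ref{lem:count} with $\xi(r)=\xi_i^*(r)$. A private vertex lies on at most one, and $\kappa\ge1$.
\end{proof}

\subsection{Removing the colors}

In the union of all the arcs, a path could change color at a shared vertex. We prevent this by attaching to each vertex a position, which every color moves in its own direction. For positive integers $\Lambda,J$, let $\Gamma(\Lambda,J)=(\mathbb Z/(J\Lambda^2+1)\mathbb Z)^2$, and for $b\in[\Lambda]$ let $\delta(b)=(b,b^2)\in\Gamma(\Lambda,J)$.

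\begin{lemma}\label{lem:convex}
Let $\ell\le J$ and $b,b_1,\dots,b_\ell\in[\Lambda]$. If $\sum_{i=1}^\ell\delta(b_i)=\ell\,\delta(b)$ in $\Gamma(\Lambda,J)$, then $b_i=b$ for all $i$.
\end{lemma}
\begin{proof}
Computed over the integers, all coordinates on both sides lie in $[0,J\Lambda^2]$. Hence the equation holds over the integers, and $\sum_i(b_i-b)^2=\ell b^2-2\ell b^2+\ell b^2=0$.
\end{proof}

Take a template with $J$ layers, identify its colors with $[M]$, and let $\Gamma=\Gamma(M,J)$. Its \emph{lift} is the following directed graph $G$. For each $w\in W$ and $p\in\Gamma$ there is a \emph{main edge} $(w,p)^-\to(w,p)^+$, which we say lies above $w$. For each color $\omega$ and each $p\in\Gamma$ there is a demand $(\omega,p)$ from a new vertex $u_{\omega,p}$ to a new vertex $v_{\omega,p}$. For each $\omega$ and $p$ we also add the following edges, called \emph{links}:
\begin{itemize}
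\item $u_{\omega,p}\to(w,p)^-$ for each start vertex $w$ of $\omega$;
\item $(w,p)^+\to(w',p+\delta(\omega))^-$ for each $\omega$-arc $(w,w')$;
\item $(w,p+(J-1)\delta(\omega))^+\to v_{\omega,p}$ for each end vertex $w$ of $\omega$.
\end{itemize}
The graph $G$ has $2J+2$ layers, and each edge goes from one layer to the next. For a demand $(\omega,p)$ and a vertex $w\in W_\ell$, the \emph{image} of $w$ is the main edge at $(w,p+(\ell-1)\delta(\omega))$. For fixed $\omega$ and $w$, each main edge above $w$ is the image of $w$ for exactly one $p$.

\begin{lemma}\label{lem:lift}
The directed paths from $u_{\omega,p}$ to $v_{\omega,p}$ are exactly the images of the $\omega$-paths. Each has $2J+1$ edges. They are also the only paths with at most $2J+1$ edges between these vertices when directions are ignored. Every link lies on paths of at most one demand.
\end{lemma}
\begin{proof}
A directed path from $u_{\omega,p}$ to $v_{\omega,p}$ uses $J-1$ links of the second type, whose displacements add up to $(J-1)\delta(\omega)$. By Lemma~\ref{lem:convex}, they all come from $\omega$-arcs, so the path is the image of an $\omega$-path. The converse is immediate. An undirected path from the first layer to the last with at most $2J+1$ edges must advance at every edge. Finally, a link of the second type determines $\omega$ by its displacement, and then determines $p$ by its layer and position. Every other link is incident to a terminal of its demand.
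\end{proof}

\section{Hardness for Flow and Network Design LPs}\label{sec:apps}

We now prove Theorem~\ref{thm:reduction} for each LP. Since $T=2mL$, the gap we need is $(q-1)/(2T)$.

\subsection{Multicommodity flow}

Let $G$ be the lift of the flow template, with unit capacities. It has $M|\Gamma|$ demands.

If the program accepts, then by Lemmas~\ref{lem:flow}(i) and~\ref{lem:lift} the $TK|\Gamma|$ main edges above $X$ meet every path of every demand. So the maximum flow is at most $TK|\Gamma|$, and the concurrent flow is at most $TK/M$.

If the program rejects, let demand $(\omega,p)$ send $1/\kappa$ units along the image of $P_\omega$. A main edge above $w$ is used by one demand for each color $\omega$ with $w\in P_\omega$, so its load is at most $1$. A link has load at most $1/\kappa\le1$. So the concurrent flow is at least $1/\kappa=(q-1)K/M$, and the maximum flow is at least $(q-1)K|\Gamma|$.

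This gives a gap of $(q-1)/T$ for (d). For (e), ignore directions and impose the length bound $2Tq+1$. By Lemma~\ref{lem:lift}, the allowed paths do not change.

\subsection{\textsc{Directed Steiner Network} and \textsc{Shallow-Light Steiner Network}}\label{sec:dsn}

Let $G=(V,E)$ be the lift of the design template, and let $k=2T+1$. Because every edge has cost $1$, we must make the links negligible. We do this by superimposing many copies of $G$ that share their links.

Let $\Lambda=|V|+|E|+Tk$ and $\Gamma'=\Gamma(\Lambda,T)$. For $v\in V$, let $\ell(v)\in\{0,\dots,T\}$ be the number of layers of main edges that precede $v$. For $\pi\in\Gamma'$ and $b\in[\Lambda]$, the map
\[
v\mapsto\bigl(v,\ \pi+\ell(v)\delta(b)\bigr)
\]
places a copy of $G$, with its demands, on the vertex set $V\times\Gamma'$. Let $G'$ be the union of these $\Lambda|\Gamma'|$ copies, and let $\mathcal S'$ be the union of their demands. We use three properties of $G'$.
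\begin{itemize}
\item Links preserve the second coordinate, so $G'$ has at most $|E||\Gamma'|$ links.
\item A main edge or a demand determines $b$ by its displacement, and then determines $\pi$. So the copies have disjoint sets of main edges and of demands.
\item A directed path for a demand of copy $(\pi,b)$ has $T$ main edges with total displacement $T\delta(b)$. By Lemma~\ref{lem:convex}, it stays inside that copy.
\end{itemize}
Put $U=\Lambda|\Gamma'|\cdot K|\Gamma|$ and $\theta=2TU$.

If the program accepts, buy all links and, in every copy, the main edges above $X$. This connects all demands by Lemma~\ref{lem:design}(i). It costs at most $TU+|E||\Gamma'|\le\theta$.

If the program rejects, consider a demand $d\in\mathcal S'$ of color $\omega$, and let $C_d$ be the image of $C_\omega$ in the copy of $d$. By Lemmas~\ref{lem:design}(ii) and~\ref{lem:lift}, $C_d$ meets all paths for $d$, and each edge lies in at most $\kappa$ of these sets. By Lemma~\ref{lem:cuts}, the LP value is at least
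\[
\frac{|\mathcal S'|}{\kappa}=\frac{\Lambda|\Gamma'|\cdot M|\Gamma|}{\kappa}=(q-1)U=\frac{q-1}{2T}\,\theta .
\]

All directed paths for the demands have exactly $k$ edges, so this proves the theorem for (b), with or without the length bound $k$. The graph $G'$ is layered, with all demands going from the first layer to the last. Ignoring directions and imposing the bound $k$ therefore leaves the allowed paths unchanged, which proves it for (c).

\subsection{\textsc{Directed $k$-Spanner}}

In the spanner LP the demands are exactly the edges. We make two additions to $G'$.

First, for each $d\in\mathcal S'$ add an edge $e_d$ from its source to its sink. Second, for each of the $T$ layers of main edges, add a directed path on $k-1$ new vertices. Add an edge from the tail of each main edge of that layer to the first vertex of the path, and an edge from the last vertex of the path to the head of each such main edge. Call the edges of this second kind \emph{auxiliary}. There are at most $|V||\Gamma'|+Tk$ of them, and they span every main edge by a path with exactly $k$ edges.

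If the program accepts, take the solution from Section~\ref{sec:dsn} together with all auxiliary edges. Links and auxiliary edges span themselves, main edges are spanned by auxiliary edges, and each $e_d$ is spanned by a path with $k$ edges in $G'$. The cost is at most
\[
TU+(|E|+|V|)|\Gamma'|+Tk\ \le\ TU+\Lambda|\Gamma'|\ \le\ \theta .
\]

Suppose the program rejects. Sources have no incoming edges and sinks have no outgoing edges, so a path spanning $e_d$ cannot use another edge $e_{d'}$. A path from a source to a sink that uses auxiliary edges has more than $k$ edges. Thus the allowed paths for $e_d$ are $e_d$ itself and the paths for $d$ in $G'$, and $C_d\cup\{e_d\}$ meets them all. Every edge still lies in at most $\kappa$ of these sets, so the LP value is at least $(q-1)U$ by Lemma~\ref{lem:cuts}. This proves the gap for (a).

\subsection{Complexity and consequences}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:reduction}]
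Each of $|W|$, $M$, $|\Gamma|$, $\Lambda$ and $|\Gamma'|$ is at most $(Lq^m)^{O(1)}$, and hence so is $n$. Each vertex is named by a tuple of $O(\log n)$ bits. Whether two vertices form an edge or a demand can be decided from their names. When a color or a copy is involved, it is read from a terminal or from the displacement. The remaining conditions concern at most two consecutive steps of the checker, and need $\polylog n$ operations and $O(1)$ lookups in the program. All pairs can be tested in parallel. Every demand has an allowed path by Lemmas~\ref{lem:design} and~\ref{lem:flow}. For (a)--(c) we have $D=k=4mL+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A NAND circuit with $N$ gates and given inputs becomes a program with $L=O(N)$ instructions and $m=O(\log N)$. We use one register for each input and each gate. An input is written as a constant, and a gate $b$ with inputs $a,a'$ is computed by $z_b\leftarrow z_a$ followed by $z_b\leftarrow1-z_{a'}z_b$. The output gate comes last.

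Fix an integer $c>1/\epsilon$, and find a prime $q$ with $\log q=\Theta(\log^cN)$ by parallel search. Theorem~\ref{thm:reduction} gives an instance with $\log n=O(\log^{c+1}N)$ and gap $2^{\Omega(\log^cN)}$. Since $(c+1)(1-\epsilon)<c$, this gap exceeds $2^{\log^{1-\epsilon}n}$ for large $N$. An approximation algorithm therefore determines the output of the circuit. If its depth is $\polylog n$, then the total depth is $\polylog N$, and every problem in $\mathrm P$ has polylogarithmic depth. The reduction is deterministic, so the same implication holds for randomized algorithms.

Conversely, each of (a)--(e) has a polynomial-size formulation in terms of edge flows, using a time-expanded graph when there is a length bound. Its optimum can therefore be computed in polynomial time.

Finally, if every problem in $\mathrm P$ has deterministic polylogarithmic depth, then it can be solved in polylogarithmic space. Padding gives $\mathrm{EXP}=\mathrm{PSPACE}$.
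\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fine}]
For (i), use the instance from the previous proof. It has $D=O(N\log N)$ and $\log n=\polylog N$. For (ii), apply Theorem~\ref{thm:reduction} with $m=\lceil\log_2S\rceil$ and $L\le\sqrt q$. Then $n=q^{O(\log S)}$, and the gap $\Omega(\sqrt q/m)$ exceeds $n^{o(1)}$ for large $q$.
\end{proof}

\section{A lower bound in the agent model}\label{sec:agents}

We now prove Theorem~\ref{thm:agents}. The gap has the same source as before, but each agent receives only hashes of the true labels.

\subsection{The instances}

There is one agent for each $r\in\F^*$. Consider strings over the alphabet $\F^2$. The input of agent $r$ is a table $Y_r$ that assigns an element of $\F$ to each string of length less than $T$, and a bit to each string of length $T$. A string $\sigma_1\cdots\sigma_\ell$ is \emph{$r$-consistent} if
\[
\hash{\sigma_i}{r}=Y_r(\sigma_1\cdots\sigma_{i-1})\qquad\text{for all }i\le\ell .
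\]
An $r$-consistent string of length less than $T$ has exactly $q$ consistent extensions by one symbol.

Choose $Z=(\sigma^*,\beta)\in(\F^2)^T\times\{0,1\}$ uniformly. For a string $w$, let $E_r(w)$ be the set of tables for which $w$ is $r$-consistent. Let $E_r(Z)$ be the set of tables in $E_r(\sigma^*)$ that assign the bit $\beta$ to $\sigma^*$. Given $Z$, draw each $Y_r$ uniformly from $E_r(Z)$, independently.

\paragraph{Network design.}
The graph has vertices $v_0,\dots,v_T$. For each $i\in[T]$ and each label $\tau$ there is a \emph{route} $(i,\tau)$, which is a path of two edges from $v_{i-1}$ to $v_i$. Agent $r$ has a source $u_r$ with an edge to $v_0$, and its demand is $(u_r,v_T)$. The first edge of each route costs $1$, and all other edges are free. Paths from $u_r$ to $v_T$ correspond to strings of length $T$. We allow those that are $r$-consistent and have bit $1$ in $Y_r$. The probability that some agent has no allowed path is at most $q\,2^{-(q^T-1)}<0.01$.

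If $\beta=1$, then the path of $\sigma^*$ serves all agents at cost $T$. If $\beta=0$, then each allowed path of agent $r$ first leaves $\sigma^*$ through a route $(i,\tau)$ with $\tau\ne\sigma_i^*$ and $\hash{\tau}{r}=\hash{\sigma_i^*}{r}$. These sets of routes are disjoint for different $r$, so the LP value is at least $q-1$ by Lemma~\ref{lem:cuts}.

\paragraph{Multicommodity flow.}
Replace stage $i$ by $q$ consecutive stages $(i,c)$, $c\in\F$. Stage $(i,c)$ has a route $(i,\tau)$ for each label with $\tau(1)=c$, and one private route for each agent. Agent $r$ has an allowed path for each $r$-consistent string $\sigma$ of length $T$ with bit $0$. In stage $(i,c)$, this path uses the private route if $\sigma_i(1)=c$. Otherwise it uses the route $(i,\tau)$ with $\tau(1)=c$ and $\hash{\tau}{r}=\hash{\sigma_i}{r}$.

If $\beta=1$, then every allowed path uses one of the $T$ routes $(i,\sigma_i^*)$, so the flow is at most $T$. If $\beta=0$, then the $q-1$ paths of $\sigma^*$ are allowed and edge-disjoint.

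\medskip
Both graphs have $\Theta(Tq^2)$ vertices. In both cases, an algorithm as in Theorem~\ref{thm:agents} reveals $\beta$ with probability at least $2/3-0.01$.

\subsection{Round complexity}

\begin{lemma}\label{lem:rounds}
Suppose messages have $B\ge1$ bits, and let $h$ be an integer with $q^h\ge10^4q^2TB$. After $R\le T/h$ rounds, no function of the transcript equals $\beta$ with probability greater than $0.51$.
\end{lemma}

For $B=n^c$ and $n=O(q^3)$ we can take $h=O(c)$, so this lemma proves Theorem~\ref{thm:agents}.

\begin{proof}
By fixing the random bits we may assume that the algorithm is deterministic. Let $\Pi_t$ be the transcript of the first $t$ rounds, and let $\sigma^t$ be the first $th$ symbols of $\sigma^*$. For a transcript $\pi$, let $A_{r,t}(\pi)$ be the set of tables on which agent $r$ sends its first $t$ messages in $\pi$ when the other agents send theirs.

\textbf{Ideal agents.}
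In round $t$, an \emph{ideal} agent $r$ draws a fresh table uniformly from $A_{r,t-1}\cap E_r(\sigma^t)$ and sends the message prescribed for that table. If this set is empty, it sends a fixed message. Let $p_r(Z,\pi)$ and $\tilde p_r(Z,\pi)$ be the probabilities, given $Z$, that the real and the ideal agent $r$ send their messages in $\pi$ when the others send theirs. Define distributions on pairs $(Z,\pi)$ by
\[
P=\Pr(Z)\prod_rp_r,\qquad Q=\Pr(Z)\prod_r\tilde p_r,\qquad P_r=\Pr(Z)\,p_r\prod_{r'\ne r}\tilde p_{r'} .
\]
The tables are independent given $Z$, so $P$ describes the real execution. Under $Q$ all agents are ideal, and the transcript is independent of $\beta$. Under $P_r$ only agent $r$ is real. For nonnegative numbers $x_r$ we have $(1-\prod_r x_r)^+\le\sum_r(1-x_r)^+$. Hence the total variation distances satisfy
\begin{equation}\label{eq:tv}
\TV(P,Q)=\mathbb E_Q\Bigl(1-\prod_r\frac{p_r}{\tilde p_r}\Bigr)^+\le\sum_r\mathbb E_Q\Bigl(1-\frac{p_r}{\tilde p_r}\Bigr)^+=\sum_r\TV(P_r,Q).
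\end{equation}

\textbf{One real agent.}
Fix $r$, work under $P_r$, and write $Y=Y_r$. Let $M_t$ be the message of agent $r$ in round $t$. The pair $(Y,Z)$ can be generated by drawing $Y$ uniformly, choosing each symbol of $\sigma^*$ uniformly among the $q$ consistent ones, and setting $\beta=Y(\sigma^*)$. We may therefore generate round $t$ in the following order. Agent $r$ sends $M_t$, then the next $h$ symbols of $\sigma^*$ are chosen, and then the ideal agents send their messages.

It follows that, given $(\sigma^t,\Pi_{t-1})$, the table $Y$ is uniform on $A_{r,t-1}\cap E_r(\sigma^t)$. So the conditional distribution of $M_t$ is exactly the one that an ideal agent would use. By the chain rule for relative entropy,
\begin{equation}\label{eq:kl}
\mathrm{KL}(P_r\,\|\,Q)=\sum_{t=1}^RI(M_t;Z\mid\sigma^t,\Pi_{t-1}).
\end{equation}

For a random variable $V$ with values in a finite set $\mathcal V$, let $\dfc(V\mid C)=\log_2|\mathcal V|-H(V\mid C)$. Let $Y[w]$ be the part of $Y$ on the strings with prefix $w$, indexed by their suffixes. Put $\Delta_0=0$ and
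\[
\Delta_t=\dfc(Y[\sigma^t]\mid\sigma^t,\Pi_{t-1},M_t)=\dfc(Y[\sigma^t]\mid\sigma^t,\Pi_t).
\]
The two expressions agree because the ideal messages of round $t$ are independent of $Y$ given $(\sigma^t,\Pi_{t-1},M_t)$.

We claim that $\Delta_t\le(\Delta_{t-1}+B)/q^h$. Let $C=(\sigma^{t-1},\Pi_{t-1},M_t)$. Since $M_t$ has $B$ bits, $\dfc(Y[\sigma^{t-1}]\mid C)\le\Delta_{t-1}+B$. Split $Y[\sigma^{t-1}]$ into the part $Y^{\mathrm{top}}$ on suffixes of length less than $h$ and the disjoint tables $Y[\sigma^{t-1}w]$ for $w\in(\F^2)^h$. By the chain rule and subadditivity of entropy,
\[
\sum_{w}\dfc\bigl(Y[\sigma^{t-1}w]\mid C,Y^{\mathrm{top}}\bigr)\le\Delta_{t-1}+B .
\]
For each value of $(C,Y^{\mathrm{top}})$, all the terms are nonnegative. Given that value, the next $h$ symbols of $\sigma^*$ are uniform on a set of $q^h$ strings and are independent of $Y$. Hence $\dfc(Y[\sigma^t]\mid C,Y^{\mathrm{top}},\sigma^t)\le(\Delta_{t-1}+B)/q^h$. Removing $Y^{\mathrm{top}}$ from the conditioning cannot increase this quantity, which proves the claim. By induction, $\Delta_t\le2B/q^h$.

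The part of $Z$ after $\sigma^t$ is generated from $Y[\sigma^t]$ and fresh randomness by a fixed procedure, which maps a uniform table to a uniform output. By data processing, $\dfc$ of this part given $(\sigma^t,\Pi_{t-1},M_t)$ is at most $\Delta_t$. So the $t$th term of~\eqref{eq:kl} is at most $\Delta_t$, and $\mathrm{KL}(P_r\,\|\,Q)\le2RB/q^h$.

\textbf{Conclusion.}
By Pinsker's inequality and~\eqref{eq:tv},
\[
\TV(P,Q)\le q\sqrt{RB/q^h}\le0.01 .
\]
Under $Q$, a function of the transcript equals $\beta$ with probability at most $1/2$. The lemma follows.
\end{proof}

\section{Conclusion}

We have shown that estimating the value of a directed multicommodity flow, or of a distance-bounded network design LP, is as hard to parallelize as arbitrary polynomial-time computation, up to quasi-polynomial reductions. Unless $\mathrm{EXP}=\mathrm{PSPACE}$, the deterministic polylogarithmic-depth solvers for explicit positive LPs therefore have no analogue for LPs over long paths. In the agent model, a linear dependence on $D$ is necessary for network design without any assumption.

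Our reduction has quasi-polynomial size because each level of the hash tree has its own seed. It therefore does not establish $\mathrm P$-completeness under logarithmic-space reductions, and it does not rule out an $n^{\epsilon}$-approximation in polylogarithmic depth for any particular constant $\epsilon>0$ under $\mathrm{EXP}\ne\mathrm{PSPACE}$. Both questions remain open. The construction also relies on having many sources, so it says nothing about the LP for Directed Steiner Tree.

\begin{thebibliography}{99}\small
\setlength{\itemsep}{0pt}
\bibitem{ANRW15} N.~Alon, N.~Nisan, R.~Raz, and O.~Weinstein. Welfare maximization with limited interaction. In \emph{FOCS}, 2015.
\bibitem{AKR12} B.~Awerbuch, R.~Khandekar, and S.~Rao. Distributed algorithms for multicommodity flow problems via approximate steepest descent framework. \emph{ACM Trans. Algorithms}, 2012.
\bibitem{AL94} B.~Awerbuch and T.~Leighton. Improved approximation algorithms for the multi-commodity flow problem and local competitive routing in dynamic networks. In \emph{STOC}, 1994.
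\bibitem{Beh46} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA}, 1946.
\bibitem{BBMRY13} P.~Berman, A.~Bhattacharyya, K.~Makarychev, S.~Raskhodnikova, and G.~Yaroslavtsev. Approximation algorithms for spanner problems and Directed Steiner Forest. \emph{Inf. Comput.}, 2013.
\bibitem{BEGKN94} M.~Blum, W.~Evans, P.~Gemmell, S.~Kannan, and M.~Naor. Checking the correctness of memories. \emph{Algorithmica}, 1994.
\bibitem{Bor77} A.~Borodin. On relating time and space to size and depth. \emph{SIAM J. Comput.}, 1977.
\bibitem{CD18} K.~Censor-Hillel and M.~Dory. Distributed spanner approximation. In \emph{PODC}, 2018.
\bibitem{CK09} J.~Chuzhoy and S.~Khanna. Polynomial flow-cut gaps and hardness of directed cut problems. \emph{J. ACM}, 2009.
\bibitem{DK26} J.~Diakonikolas and G.~Kornowski. Nearly-tight oracle complexity of packing and covering linear programs. arXiv:2611.30805, 2026.
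\bibitem{DKZ22} M.~Ding, R.~Kyng, and P.~Zhang. Two-commodity flow is equivalent to linear programming under nearly-linear time reductions. In \emph{ICALP}, 2022.
\bibitem{DK11} M.~Dinitz and R.~Krauthgamer. Directed spanners via flow-based linear programs. In \emph{STOC}, 2011.
\bibitem{DN17} M.~Dinitz and Y.~Nazari. Distributed distance-bounded network design through distributed convex programming. In \emph{OPODIS}, 2017. arXiv:1703.07417.
\bibitem{DLR79} D.~Dobkin, R.~J. Lipton, and S.~Reiss. Linear programming is log-space hard for P. \emph{Inf. Process. Lett.}, 1979.
\bibitem{EP07} M.~Elkin and D.~Peleg. The hardness of approximating spanner problems. \emph{Theory Comput. Syst.}, 2007.
\bibitem{FK97} U.~Feige and J.~Kilian. Making games short. In \emph{STOC}, 1997.
\bibitem{GK07} N.~Garg and J.~K\"onemann. Faster and simpler algorithms for multicommodity flow and other fractional packing problems. \emph{SIAM J. Comput.}, 2007.
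\bibitem{HHS23} B.~Haeupler, D.~E. Hershkowitz, and T.~Saranurak. Maximum length-constrained flows and disjoint paths: distributed, deterministic, and fast. In \emph{STOC}, 2023.
\bibitem{HJLSW25} B.~Haeupler, Y.~Jiang, Y.~Long, T.~Saranurak, and S.~Wang. Parallel $(1+\epsilon)$-approximate multi-commodity min-cost flow in almost optimal depth and work. In \emph{FOCS}, 2025.
\bibitem{Hes03} W.~Hesse. Directed graphs requiring large numbers of shortcuts. In \emph{SODA}, 2003.
\bibitem{Ita78} A.~Itai. Two-commodity flow. \emph{J. ACM}, 1978.
\bibitem{KRR16} Y.~T. Kalai, R.~Raz, and O.~Regev. On the space complexity of linear programming with preprocessing. In \emph{ITCS}, 2016.
\bibitem{KRR14} Y.~T. Kalai, R.~Raz, and R.~D. Rothblum. How to delegate computations: the power of no-signaling proofs. In \emph{STOC}, 2014.
\bibitem{KUW86} R.~M. Karp, E.~Upfal, and A.~Wigderson. Constructing a perfect matching is in random NC. \emph{Combinatorica}, 1986.
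\bibitem{KMW06} F.~Kuhn, T.~Moscibroda, and R.~Wattenhofer. The price of being near-sighted. In \emph{SODA}, 2006.
\bibitem{Lad75} R.~E. Ladner. The circuit value problem is log space complete for P. \emph{SIGACT News}, 1975.
\bibitem{LN93} M.~Luby and N.~Nisan. A parallel approximation algorithm for positive linear programming. In \emph{STOC}, 1993.
\bibitem{LFKN92} C.~Lund, L.~Fortnow, H.~Karloff, and N.~Nisan. Algebraic methods for interactive proof systems. \emph{J. ACM}, 1992.
\bibitem{Mer87} R.~C. Merkle. A digital signature based on a conventional encryption function. In \emph{CRYPTO}, 1987.
\bibitem{NW93} N.~Nisan and A.~Wigderson. Rounds in communication complexity revisited. \emph{SIAM J. Comput.}, 1993.
\bibitem{PST95} S.~A. Plotkin, D.~B. Shmoys, and \'E.~Tardos. Fast approximation algorithms for fractional packing and covering problems. \emph{Math. Oper. Res.}, 1995.
\bibitem{Ser91} M.~Serna. Approximating linear programming is log-space complete for P. \emph{Inf. Process. Lett.}, 1991.
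\bibitem{SS91} M.~Serna and P.~Spirakis. Tight RNC approximations to max flow. In \emph{STACS}, 1991.
\bibitem{TX98} L.~Trevisan and F.~Xhafa. The parallel complexity of positive linear programming. \emph{Parallel Process. Lett.}, 1998.
\bibitem{You01} N.~E. Young. Sequential and parallel algorithms for mixed packing and covering. In \emph{FOCS}, 2001.
\bibitem{You14} N.~E. Young. Nearly linear-work algorithms for mixed packing/covering and facility-location linear programs. arXiv:1407.3015, 2014.
\end{thebibliography}

\end{document}
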